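\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,bm,hyperref}
\usepackage[left=2.5cm,right=2.5cm,top=3.2cm,bottom=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\leb}{leb}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ASL}{ASL}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The multiplicative Groshev theorem on manifolds]{The multiplicative Groshev theorem on nondegenerate manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nondegenerate submanifold of $\R^n$ is of multiplicative Groshev type for divergence, solving a problem posed by Beresnevich, Bernik, Kleinbock, and Margulis in 2002. The theorem allows an arbitrary inhomogeneous shift and is the exact converse of the known convergence theorem. The proof rests on the joint equidistribution of several nonlinear lifts of one horocycle, which we obtain from the Weyl differencing of Kloosterman phases that Vinogradov applied to a single lift.
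\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Typical points of a curved manifold are expected to be no better and no worse approximable than typical points of the ambient space. Kleinbock and Margulis \cite{KM} confirmed this at the level of exponents, using dynamics on the space of lattices, and so proved conjectures of Baker and Sprind\v zuk. The subject that grew out of their work is surveyed in \cite{BK}.

A finer question is whether the Khintchine--Groshev theorem, in which a single series separates null sets from sets of full measure, survives on a manifold. When the height of a linear form is its largest coefficient, the answer is yes. The convergence half is in \cite{Ber,BKM} and the divergence half in \cite{BBKM}. When the height is the product of the coefficients, only the convergence half was obtained \cite{BKM}. The divergence half is part of a conjecture in \cite[Sec.~8.5]{BKM} and was posed as \cite[Problem~2]{BBKM}. The survey \cite{BK} records it as open even in the plane. We prove it here in all dimensions.

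\subsection{Results}

Let $n\ge2$ and let $U\subset\R^d$ be open. A map $f\colon U\to\R^n$ is \emph{$l$-nondegenerate} at a point if it is $C^l$ near that point and its partial derivatives there of orders $1,\dots,l$ span $\R^n$. It is \emph{nondegenerate} if at almost every point it is $l$-nondegenerate for some $l$. Given $\theta\in\R$ and a nonnegative function $\Psi$, we consider the inequality
\begin{equation}\label{eq:main}
\|\bm q\cdot f(t)+\theta\|<\Psi(\bm q),\qquad \bm q=(q_1,\dots,q_n)\in\Z^n,
\end{equation}
where $\|\cdot\|$ is the distance to the nearest integer. The following is due to Bernik, Kleinbock, and Margulis for $\theta=0$, and to Badziahin, Beresnevich, and Velani in general.

\begin{theorem}[{\cite{BKM,BBV}}]\label{th:conv}
Let $f$ parametrize a nondegenerate manifold. Suppose that $\Psi$ is a nonincreasing function of each of $|q_1|,\dots,|q_n|$ and that $\sum_{\bm q}\Psi(\bm q)<\infty$. Then for almost every $t$ the inequality \eqref{eq:main} has finitely many solutions.
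\end{theorem}

The multiplicative case is $\Psi(\bm q)=\psi(\Pi_+(\bm q))$, where $\psi$ is nonincreasing and $\Pi_+(\bm q)=\prod_i\max\{1,|q_i|\}$. The series in Theorem \ref{th:conv} then converges exactly when $\sum_h\psi(h)(\log h)^{n-1}$ does. Our main result is the converse.

\begin{theorem}\label{th:main}
Let $f\colon U\to\R^n$ be nondegenerate, let $\theta\in\R$, and let $\psi\colon\N\to[0,\infty)$ be nonincreasing with
\begin{equation}\label{eq:div}
\sum_{h\ge1}\psi(h)(\log h)^{n-1}=\infty .
\end{equation}
Then for almost every $t\in U$ there are infinitely many $\bm q\in\N^n$ with
\[
\|\bm q\cdot f(t)+\theta\|<\psi(\Pi_+(\bm q)).
\]
\end{theorem}

No Diophantine condition is placed on $\theta$, and no smoothness is required beyond that in the definition of nondegeneracy. We deduce Theorem \ref{th:main} from a statement about general $\Psi$.

\begin{theorem}\label{th:general}
For $n\ge2$ and $l\ge1$ there is $\kappa=\kappa(n,l)>0$ with the following property. Let $f\colon U\to\R^n$ be $l$-nondegenerate almost everywhere, and let $\theta\in\R$. Let $\Psi\colon\N^n\to[0,\infty)$ be nonincreasing in $q_1$ and in $q_2$, and suppose that
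\begin{equation}\label{eq:cusp}
\sum_{\substack{\bm q\in\N^n\\ q_2,\dots,q_n\le q_1^\kappa}}\Psi(\bm q)=\infty .
\end{equation}
Then for almost every $t\in U$ the inequality \eqref{eq:main} has infinitely many solutions $\bm q\in\N^n$.
\end{theorem}

For the Veronese curve we obtain the divergence counterpart of Baker's conjecture, together with a version for monic polynomials.

\begin{corollary}\label{cor:poly}
Let $\psi$ be as in Theorem \ref{th:main}. For almost every real $t$, each of the inequalities
\begin{align*}
|q_nt^n+\dots+q_1t+q_0|&<\psi(q_1\cdots q_n),\\
|t^{n+1}+q_nt^n+\dots+q_1t+q_0|&<\psi(q_1\cdots q_n)
\end{align*}
has infinitely many solutions with $q_0\in\Z$ and $q_1,\dots,q_n\in\N$.
\end{corollary}

\subsection{Discussion}

The divergence theorems now available for one linear form are
\begin{align*}
&\text{product of the coefficients, on $\R^n$ itself,}&&\text{Schmidt \cite{Sch},}\\
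&\text{supremum norm, on nondegenerate manifolds,}&&\text{\cite{BBKM},}\\
&\text{weighted norms, on nondegenerate manifolds,}&&\text{\cite{BBV},}\\
&\text{product of the coefficients, on nondegenerate manifolds,}&&\text{Theorem \ref{th:main}.}
\end{align*}
The second and third rely on Minkowski's theorem, which handles one box of coefficients at a time. The region $\Pi_+(\bm q)\asymp h$ consists of about $(\log h)^{n-1}$ dyadic boxes. The difficulty is to show that different boxes approximate essentially different parts of the manifold.

We work only with boxes in which $q_1$ dominates, and these make up a positive proportion. Take $x=f_1$ as a coordinate and fix $q_2,\dots,q_n$. The pairs $(q_1,\ \bm q\cdot f+\theta+p)$ with $q_1,p\in\Z$ form a translate of a planar lattice. As $x$ varies, this translate traces a lift of a horocycle to $\ASL(2,\Z)\backslash\ASL(2,\R)$. The idea of passing to this space by restricting to such boxes comes from Chow and Yang \cite{CY}. They applied Str\"ombergsson's theorem on linear lifts \cite{Str} to the simultaneous multiplicative problem on lines in the plane. The simultaneous problem, for which see also \cite{CYu,CSTY,BDY}, is a separate one and is not treated here.

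Our lifts are nonlinear. Elkies and McMullen \cite{EM} proved that such lifts equidistribute, and rates were given by Browning and Vinogradov \cite{BV} for rational quadratic lifts and by Vinogradov \cite{V} for general ones. The key idea of \cite{V} is that one Weyl differencing makes the analytic phase in a twisted Kloosterman sum slowly varying, after which Weil's bound applies. Proposition \ref{prop:sum} below adapts that argument. Its uniformity in the Kloosterman frequency is what allows $\theta$ to be arbitrary.

Overlaps between boxes involve two lifts at once, so we need more than \cite{V} provides. Joint equidistribution is known without a rate \cite{DMS}, and with a rate for linear lifts \cite{SSV}. Proposition \ref{prop:equi} gives a form of it for nonlinear lifts, with a small power saving. We reach it by subdividing each Farey interval a second time and bounding the additive energy of $\SL(2,\Z)$.

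The conjecture in \cite[Sec.~8.5]{BKM} concerns every $\Psi$ that is monotone in each variable. Theorem \ref{th:general} confirms it when the series diverges over a region in which one coordinate dominates. We do not prove it for the remaining $\Psi$.

\subsection{Plan of paper}
Section \ref{sec:sums} bounds a Kloosterman sum twisted by a nondegenerate phase. Section \ref{sec:fourier} turns this bound into an equidistribution statement for Farey intervals. In Section \ref{sec:overlaps} we control overlaps in a random model of a single Farey interval, and in Section \ref{sec:measure} we transfer the result to the manifold.

\subsection{Notation}
We put $k=n-1$, $\N=\{1,2,\dots\}$, $\T=\R/\Z$, and $e(x)=e^{2\pi ix}$. The supremum norm is $|\cdot|$ and Lebesgue measure is $\leb$. Tori carry their Haar probability measures. Constants implied by $\ll$ and $O(\cdot)$ may depend on $n$, $d$, $l$, on an arbitrarily small $\eps>0$, and on the map $g$ and the cube $B$ of Lemma \ref{lem:normal}. They depend on nothing else.

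\section{Twisted Kloosterman sums}\label{sec:sums}

We first put $f$ in a convenient form. We use the standard sublevel estimate \cite[Sec.~2]{CCW}: if $j\ge1$, and $\phi$ is $C^j$ on an interval with $|\phi^{(j)}|\ge\lambda>0$, then
\begin{equation}\label{eq:sublevel}
\leb\{|\phi|<\eta\}\ll_j(\eta/\lambda)^{1/j}.
\end{equation}
By Fubini's theorem, the same bound holds on a cube of side at most $1$ when a fixed directional derivative of order $j$ is bounded below.

\begin{lemma}\label{lem:normal}
Let $l\ge2$ and let $f$ be $l$-nondegenerate almost everywhere. Near almost every point there are $C^l$ coordinates $(x,z)\in\R\times\R^{d-1}$ in which $f=(x,g(x,z))$, and a closed cube $B=I\times Z$ centered at the point, with the following property. For every $v\in\R^k$ with $|v|=1$, the function $G=v\cdot g$ satisfies at least one of
\begin{align}
\sup_{z\in Z,\ \lambda\in\R}\leb\{x\in I\colon|\partial_xG(x,z)-\lambda|<\eta\}&\ll\eta^{1/l}\quad\text{for all }\eta>0,\label{eq:a}\\
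\leb\{(x,z)\in B\colon|\nabla_zG(x,z)|<\eta\}&\ll\eta^{1/l}\quad\text{for all }\eta>0.\label{eq:b}
\end{align}
\end{lemma}

\begin{proof}
The set of $l$-nondegenerate points is open. At each of them some derivative of $f_1$ of order between $1$ and $l$ is nonzero, so $\nabla f_1\ne0$ almost everywhere by \eqref{eq:sublevel}. At such a point $f_1$ is the first coordinate of a $C^l$ chart, and $l$-nondegeneracy does not depend on the chart.

Let $\lambda$ be the value of $\partial_xG$ at the point. Some derivative of $G-\lambda x$ of order between $1$ and $l$ is nonzero there. So either $\partial_x^jG\ne0$ for some $2\le j\le l$, or some $\partial_{z_i}G$ has a nonzero directional derivative of order $j$ with $0\le j\le l-1$. These conditions are open in $(v,x,z)$, and the sphere $|v|=1$ is compact. Hence on a small cube, for each $v$, one of finitely many such derivatives is bounded below by a constant independent of $v$. Now \eqref{eq:sublevel} gives \eqref{eq:a} in the first case and \eqref{eq:b} in the second, where $j=0$ is trivial.
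\end{proof}

From now on $g$ and $B$ are fixed. We may assume that $g$ is $C^l$ on a neighborhood of $B$, and that the side of $B$ is a power of $2$ not exceeding $\frac12$. When $d=1$ the variable $z$ is absent and \eqref{eq:a} always holds.

Let $B'=I'\times Z'\subset B$ be a product of intervals. For squarefree $c\in\N$, $m\in\Z$, and nonzero $v\in\Z^k$, define
\[
S=S_c(m,v)=\int_{Z'}\sum_{\substack{a/c\in I'\\(a,c)=1}}e\left(\frac{m\bar a}{c}+c\,v\cdot g\left(\frac ac,z\right)\right)dz,
\]
where $a\bar a\equiv1\pmod c$. Put $G=v\cdot g$. Its derivatives of order at most two are $O(|v|)$. There are two cases, according to the estimate that $G/|v|$ satisfies.

Suppose first that \eqref{eq:b} holds. Apart from a set of measure $O(c^{-2/3})$, divide $Z'$ into cubes $\omega$ of side $c^{-2/3}$, with centers $z_\omega$. On $\omega$, the function $cG(a/c,\cdot)$ differs from its linear Taylor polynomial by $O(|v|c^{-1/3})$. If $|\nabla_zG(a/c,z_\omega)|\ge c^{-1/6}$, it follows that
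\[
\int_\omega e(cG(a/c,z))\,dz\ll|v|c^{-1/6}\leb(\omega).
\]
For the remaining pairs $(a,\omega)$, we have $|\nabla_zG|/|v|\ll c^{-1/6}$ at all points $(x,z)\in I\times\omega$ with $|x-a/c|<1/(2c)$. By \eqref{eq:b}, the sum of $\leb(\omega)$ over these pairs is $O(c^{1-1/(6l)})$. Therefore
\begin{equation}\label{eq:caseb}
S\ll|v|c^{1-1/(6l)}.
\end{equation}

Suppose now that \eqref{eq:a} holds. Fix $z$, put $F(x)=G(x,z)$, and let $S_z$ be the sum over $a$. Set $H=\lfloor c^{1/4}\rfloor$ and
\[
K_h(a)=\begin{cases}e\bigl(m(\overline{a+h}-\bar a)/c\bigr),&(a(a+h),c)=1,\\0,&\text{otherwise.}\end{cases}
\]
For $1\le h\le H$, Taylor's theorem gives
\[
cF((a+h)/c)-cF(a/c)=hF'(a/c)+O(|v|H^2/c).
\]
The Weyl--van der Corput inequality \cite[Sec.~2.3]{GK} therefore yields
\begin{equation}\label{eq:weyl}
|S_z|^2\ll\frac{c^2}{H}+|v|cH^2+\frac cH\sum_{h=1}^H|T_h|,\qquad T_h=\sum_{a/c\in I'}K_h(a)\,e(hF'(a/c)).
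\end{equation}

Consider the complete sums $\widehat K_h(j)=\sum_{a\bmod c}K_h(a)e(ja/c)$. By the Chinese remainder theorem, $\widehat K_h(j)$ is a product of sums of the same shape over the primes $p\mid c$, with $m$ and $j$ multiplied by a unit. Let $p\nmid j$. If $p\mid mh$, the local factor is a complete linear sum with at most two terms removed, so it is $O(1)$. If $p\nmid mh$, the phase is a rational function with three simple poles, and Weil's bound \cite{Bom} shows that the factor is $O(p^{1/2})$. Using the trivial bound when $p\mid j$, we obtain
\[
\widehat K_h(j)\ll c^{1/2+\eps}(j,c)^{1/2}.
\]
Since $\sum_{1\le j\le c}(j,c)^{1/2}/j\ll c^\eps$, completion shows that the sum of $K_h(a)-\widehat K_h(0)/c$ over any interval is $O(c^{1/2+\eps})$. The function $e(hF'(x))$ has Lipschitz constant $O(|v|H)$, and $|\widehat K_h(0)|\le c$. Summation by parts thus gives
\begin{equation}\label{eq:Th}
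|T_h|\le c\left|\int_{I'}e(hF'(x))\,dx\right|+O\bigl(|v|Hc^{1/2+\eps}\bigr).
\end{equation}

To average the integral over $h$, we open the square and sum the geometric series:
\begin{align*}
\frac1H\sum_{h=1}^H\left|\int_{I'}e(hF'(x))\,dx\right|^2
&\ll H^{-1/2}+\leb\bigl\{(x,x')\in I^2\colon\|F'(x)-F'(x')\|<H^{-1/2}\bigr\}\\
&\ll|v|H^{-1/(2l)}.
\end{align*}
In the last step we fixed $x'$ and applied \eqref{eq:a} once for each of the $O(|v|)$ integers that can be close to $F'(x)-F'(x')$. By \eqref{eq:weyl}, \eqref{eq:Th}, and the Cauchy--Schwarz inequality, $|S_z|^2\ll|v|c^{2-1/(16l)}$. Integrating over $z$ and recalling \eqref{eq:caseb}, we arrive at the following bound.

\begin{proposition}\label{prop:sum}
Uniformly in squarefree $c$, in $m\in\Z$, in nonzero $v\in\Z^k$, and in $B'$, we have
\[
S_c(m,v)\ll|v|\,c^{1-1/(32l)}.
\]
\end{proposition}

\section{Fourier decomposition}\label{sec:fourier}

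Let $M=\left(\begin{smallmatrix}a&a'\\c&c'\end{smallmatrix}\right)$ be an integer matrix with $c,c'>0$ and $a'c-ac'=1$. We attach to it the interval $I_M=[a/c,a'/c']$, of length $1/(cc')$, together with
\begin{equation}\label{eq:Axi}
A(M,z)=\bigl(c\,g(a/c,z),\ c'g(a'/c',z)\bigr)\in\R^{k\times2},\qquad\xi(M)=(\theta c,\theta c')\in\R^2 .
\end{equation}
Here $g$ is a column vector and $\xi$ is a row vector. We will show that, for a suitable family of intervals, $A$ is equidistributed modulo one and independent of $\xi$.

Let $C$ be a large power of $2$. Let $\mathcal F$ be the set of matrices $M$ as above with
\[
C/2<c,c'\le C,\qquad c\text{ squarefree},\qquad a/c\in I'.
\]
The endpoints of $I_M$ are consecutive Farey fractions of order $C$, so these intervals have disjoint interiors. The range $(C/2,C]$ contains at most $c$ integers and $c'\equiv-\bar a\pmod c$. Hence $M$ is determined by $a$ and $c$, and $\#\mathcal F\ll C^2$.

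We also need a lower bound. The congruence $ac'\equiv-1\pmod c$, with $a$ and $c'$ in intervals of $X\le c$ and $Y\le c$ integers, has $\varphi(c)XY/c^2+O(c^{1/2+\eps})$ solutions. This is a standard consequence of Weil's bound; see \cite{Shp}. Summing over squarefree $c$ gives
\begin{equation}\label{eq:count}
\#\mathcal F\gg C^2\leb(I')\qquad\text{if }\leb(I')\ge C^{-1/3}.
\end{equation}

For $L\ge1$, call a function $\Phi(\alpha,\xi)$ on $\T^r\times\T^2$ \emph{$L$-regular} if $|\Phi|\le1$ and $\Phi$ is $L$-Lipschitz. We write $\Phi_0(\alpha,\xi)=\int_{\T^r}\Phi(\alpha_*,\xi)\,d\alpha_*$, a function of $\xi$ alone.

\begin{lemma}\label{lem:fejer}
Let $\beta>0$, and let $\nu$ be a measure on $\T^r\times\T^2$ of mass $O(1)$. Suppose that
\[
\int e(v\cdot\alpha+j\cdot\xi)\,d\nu\ll N^2C^{-\beta}
\]
whenever $v\in\Z^r$, $j\in\Z^2$, $0<|v|\le N$, and $|j|\le N$. Then for every $L$-regular $\Phi$,
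\[
\int(\Phi-\Phi_0)\,d\nu\ll_r LC^{-\beta/(2r+10)}.
\]
\end{lemma}

\begin{proof}
The Fej\'er mean of $\Phi$ of order $N$ approximates $\Phi$ to within $O(LN^{-1/2})$. Its terms with $v=0$ approximate $\Phi_0$ equally well. The other terms number $O(N^{r+2})$, and their coefficients are at most $1$ in modulus. The integral is therefore $O(LN^{-1/2}+N^{r+4}C^{-\beta})$. Take $N=\lfloor C^{\beta/(r+5)}\rfloor$.
\end{proof}

Proposition \ref{prop:sum} controls the first column $\alpha(M,z)=c\,g(a/c,z)$ of $A(M,z)$.

\begin{lemma}\label{lem:column}
Let $\delta_0=1/(40l(2k+10))$. For every $L$-regular $\Phi$ on $\T^k\times\T^2$,
\[
\frac1{C^2}\int_{Z'}\sum_{M\in\mathcal F}(\Phi-\Phi_0)\bigl(\alpha(M,z),\xi(M)\bigr)\,dz\ll LC^{-\delta_0}.
\]
\end{lemma}

\begin{proof}
Fix $c$, and detect the congruence $c'\equiv-\bar a\pmod c$ with additive characters. The terms of $\mathcal F$ with this $c$ contribute
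\[
e(j_1\theta c)\sum_{m\bmod c}\lambda_mS_c(m,v),\qquad\lambda_m=\frac1c\sum_{C/2<c'\le C}e\left(\left(j_2\theta+\frac mc\right)c'\right),
\]
to $\int_{Z'}\sum_Me(v\cdot\alpha+j\cdot\xi)\,dz$. Summing the geometric series shows that $\sum_m|\lambda_m|\ll\log C$, uniformly in $j_2\theta$. By Proposition \ref{prop:sum}, Lemma \ref{lem:fejer} applies with $\beta=1/(40l)$.
\end{proof}

To reach the second column we subdivide each interval. Let $D$ be the largest power of $2$ not exceeding $C^{\delta_0/2}$, and put $R=CD$. Let $\mathcal G$ be the set of
\[
\gamma=\begin{pmatrix}b_1&b_2\\b_3&b_4\end{pmatrix}\in\SL(2,\Z)
\]
with nonnegative entries and both column sums in $(D/2,D]$. Each coprime pair of column sums occurs exactly once, so $D^2\ll\#\mathcal G\le D^2$.

The fractions $b_3/(b_1+b_3)$ and $b_4/(b_2+b_4)$ are Farey neighbors of order $D$ in $[0,1]$. It follows that the intervals $I_{M\gamma}$, for $M\in\mathcal F$ and $\gamma\in\mathcal G$, have disjoint interiors, and that $I_{M\gamma}\subset I_M$. The denominators of $M\gamma$ lie in $(R/4,R]$. On $I_M$, the map $g(\cdot,z)$ differs from its linear interpolant by $O(C^{-4})$. Consequently
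\begin{equation}\label{eq:equivariance}
A(M\gamma,z)=A(M,z)\gamma+O(DC^{-3}),\qquad\xi(M\gamma)=\xi(M)\gamma .
\end{equation}

The next lemma shows that one random column is enough to produce cancellation over $\mathcal G$.

\begin{lemma}\label{lem:energy}
Let $v,v'\in\Z^k$ be not both zero, with $|v|,|v'|\le N$, and let $|w_\gamma|\le1$. Put
\[
T(\alpha,\alpha')=\sum_{\gamma\in\mathcal G}w_\gamma\,e\bigl(\alpha\cdot(b_1v+b_2v')+\alpha'\cdot(b_3v+b_4v')\bigr).
\]
Then
\[
\int_{\T^k}\sup_{\alpha'\in\T^k}|T(\alpha,\alpha')|\,d\alpha\ll N^{3/2}D^{9/5}.
\]
\end{lemma}

\begin{proof}
Suppose first that $v$ and $v'$ are linearly dependent. Write $v=iv_0$ and $v'=i'v_0$, with $i,i'$ coprime integers and $v_0\in\Z^k$ nonzero. Collect the terms according to the primitive column vector $y=\gamma\binom{i}{i'}$, which satisfies $|y|\le2ND$. This gives
\[
T=\sum_y\rho(y)\,e(y_1\,\alpha\cdot v_0+y_2\,\alpha'\cdot v_0).
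\]
Two matrices with the same $y$ differ by an integer multiple of the matrix $y\,(i',-i)$. Thus $|\rho(y)|\ll1+D/|y|$, and $\sum_y|\rho(y)|^2\ll N^2D^{2+\eps}$. Since $\alpha\cdot v_0$ is uniformly distributed on $\T$, Parseval's identity and the Cauchy--Schwarz inequality give
\[
\int\sup_{\alpha'}|T|\,d\alpha\le\sum_{y_2}\Bigl(\sum_{y_1}|\rho(y)|^2\Bigr)^{1/2}\ll N^{3/2}D^{3/2+\eps}.
\]

Suppose next that $v$ and $v'$ are independent, so that $(\alpha\cdot v,\alpha\cdot v')$ is uniformly distributed on $\T^2$. For an integer matrix $h=\left(\begin{smallmatrix}h_1&h_2\\h_3&h_4\end{smallmatrix}\right)$, let $\rho(h)$ count the $\gamma\in\mathcal G$ with $\gamma+h\in\mathcal G$. This vanishes unless $|h|\le D$. Expanding $|T|^2$ and arguing as before, we find
\begin{equation}\label{eq:L4}
\int\sup_{\alpha'}|T|^2\,d\alpha\le\sum_{h_3,h_4}\Bigl(\sum_{h_1,h_2}\rho(h)^2\Bigr)^{1/2}\ll D\Bigl(\sum_h\rho(h)^2\Bigr)^{1/2}.
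\end{equation}

We claim that $\rho(h)\ll D^{1+\eps}$ for $h\ne0$. We count all $\gamma$ with $|\gamma|\le D$ and $\det\gamma=\det(\gamma+h)=1$. After multiplying on the left or right by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, we may assume $h_1\ne0$. The two determinant conditions give
\[
h_1b_4+h_4b_1-h_2b_3-h_3b_2+\det h=0,
\]
which determines $b_4$ from the other entries. Multiplying by $h_1b_1$ and using $b_1b_4=1+b_2b_3$, we get
\[
(h_1b_2-h_2b_1)(h_1b_3-h_3b_1)=-h_1^2-b_1(b_1+h_1)\det h .
\]
The right side vanishes for at most two values of $b_1$, and each of these allows $O(D)$ pairs $(b_2,b_3)$. Every other $b_1$ allows $O(D^\eps)$ pairs, by the divisor bound. This proves the claim.

Since $\rho(0)\le D^2$ and $\sum_h\rho(h)\le D^4$, we have $\sum_h\rho(h)^2\ll D^{5+\eps}$. So \eqref{eq:L4} is $O(D^{7/2+\eps})$, and the integral in the lemma is $O(D^{7/4+\eps})$.
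\end{proof}

\begin{proposition}\label{prop:equi}
There is $\delta=\delta(n,l)\in(0,1)$ such that, for every $L$-regular $\Phi$ on $\T^{k\times2}\times\T^2$, and uniformly in $B'$ and $\theta$,
\[
\frac1{R^2}\int_{Z'}\sum_{M\in\mathcal F}\sum_{\gamma\in\mathcal G}(\Phi-\Phi_0)\bigl(A(M\gamma,z),\xi(M\gamma)\bigr)\,dz\ll LC^{-\delta}.
\]
\end{proposition}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:fejer}. Take a character with frequencies $v,v'$ on the two columns of $A$ and frequency $j$ on $\xi$. Assume that all three have norm at most $N$ and that $(v,v')\ne0$.

By \eqref{eq:equivariance}, the sum of this character over $\gamma$ equals $T(\alpha,\alpha')+O(ND^3C^{-3})$. Here $\alpha,\alpha'$ are the columns of $A(M,z)$, and the weights in $T$ are $w_\gamma=e(j\cdot(\xi\gamma))$ with $\xi=\xi(M)$. The function
\[
T^*(\alpha,\xi)=D^{-2}\sup_{\alpha'}|T(\alpha,\alpha')|
\]
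is $O(ND)$-regular on $\T^k\times\T^2$. By Lemma \ref{lem:energy}, its mean over $\alpha$ is $O(N^{3/2}D^{-1/5})$ for every $\xi$. Applying Lemma \ref{lem:column} to $T^*$, we see that the Fourier coefficient in question is
\[
\ll N^{3/2}D^{-1/5}+NDC^{-\delta_0}+NDC^{-3}\ll N^2C^{-\delta_0/10}.
\]
Lemma \ref{lem:fejer} with $r=2k$ gives the result, with $\delta=\delta_0/(40k+100)$.
\end{proof}

\section{Overlap terms}\label{sec:overlaps}

Seen on one interval $I_M$, a linear form is nearly an affine function, and so is described by its values at the two endpoints. This section studies the resulting model when $A$ is Haar random.

For $y=(y_1,y_2)$ with $y_1<0<y_2$, put $\ell(y)=y_2-y_1$ and $s(y)=-y_1/\ell(y)$. Then
\begin{equation}\label{eq:affine}
(1-s)y_1+sy_2=\ell(y)(s-s(y)),\qquad|\det(y,y')|=\ell(y)\ell(y')\,|s(y)-s(y')|.
\end{equation}
For $P\in\{2,4,8,\dots\}$, let $\Delta_P$ be the set of such $y$ with $P\le\ell(y)<2P$ and $\frac14\le s(y)\le\frac34$. Its area is $\frac34P^2$, and its points satisfy $|y|\asymp P$.

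Suppose we are given radii $r(P,u)\in[0,\frac14]$, indexed by $P$ and by row vectors $u\in\N^k$. Assume that only finitely many are nonzero and that $r(P,u)$ is nonincreasing in $u_1$. For $A\in\T^{k\times2}$ and $\xi\in\T^2$, define
\begin{equation}\label{eq:E}
E(A,\xi)=\bigcup_{P,u}\ \bigcup_{y\in\Delta_P\cap(\Z^2+uA+\xi)}\{s\colon|s-s(y)|<r(P,u)\}\subset[0,1],
\end{equation}
and put $\Sigma=\sum_{P,u}P^2r(P,u)$.

\begin{proposition}\label{prop:model}
For every $\xi$ we have $\displaystyle\int_{\T^{k\times2}}\leb E(A,\xi)\,dA\gg\min\{1,\Sigma\}$.
\end{proposition}

\begin{proof}
Let $\mathcal N(A,s)$ be the number of triples $(P,u,y)$ in \eqref{eq:E} whose interval contains $s$. Since $uA$ is uniformly distributed on $\T^2$, we have $\iint\mathcal N\,ds\,dA=\frac32\Sigma$. By the Cauchy--Schwarz inequality, it is enough to prove
\begin{equation}\label{eq:second}
\iint\mathcal N^2\,ds\,dA\ll\Sigma^2+\Sigma .
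\end{equation}

Fix $(P,u)$ and $(P',u')$, with radii $r$ and $r'$. For $y\in\Delta_P$ and $y'\in\Delta_{P'}$, let $\Omega(y,y')$ be the length of the intersection of the two intervals, and set $\Omega=0$ elsewhere. Then $\Omega\le2\min\{r,r'\}$. By \eqref{eq:affine}, $\Omega$ vanishes unless
\[
|\det(y,y')|\le8PP'\max\{r,r'\}.
\]
We will also use that, for $w\ne0$ and $\eta>0$,
\begin{equation}\label{eq:strip}
\leb\{y\in\Delta_P\colon|\det(y,w)|\le\eta\}\ll P\eta/|w|.
\end{equation}
The two chosen pairs contribute $X=\int\sum_{y,y'}\Omega(y,y')\,dA$ to \eqref{eq:second}, where $y\in\Z^2+uA+\xi$ and $y'\in\Z^2+u'A+\xi$.

If $u$ and $u'$ are linearly independent, then $uA$ and $u'A$ are independent and uniform. Thus $X=\iint\Omega\,dy\,dy'$, and \eqref{eq:strip} gives $X\ll rr'P^2P'^2$.

Otherwise $u=bu_0$ and $u'=b'u_0$, with $b,b'\in\N$ coprime and $u_0\in\N^k$. The point $u_0A$ is uniform on $\T^2$, and $w=b'y-by'$ lies in $\Z^2+(b'-b)\xi$. The map $(m,m')\mapsto b'm-bm'$ sends $\Z^2\times\Z^2$ onto $\Z^2$, with kernel $\{(bm,b'm)\colon m\in\Z^2\}$. Unfolding the integral therefore gives
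\begin{equation}\label{eq:unfold}
X=\frac1{b^2}\sum_{w\in\Z^2+(b'-b)\xi}\ \int_{\R^2}\Omega\left(y,\frac{b'y-w}b\right)dy .
\end{equation}
Write $X=X_1+X_2$, where $X_1$ contains the terms with $|w|\ge\frac12$. Both parts are unchanged when $(P,u)$ and $(P',u')$ are interchanged.

To bound $X_1$, we may assume $bP'\ge b'P$. Then only $|w|\ll bP'$ contribute. Since $|\det(y,y')|=|\det(y,w)|/b$, the bound \eqref{eq:strip} gives
\[
X_1\ll\frac{rr'P^2P'}{b}\sum_{1/2\le|w|\ll bP'}\frac1{|w|}\ll rr'P^2P'^2 .
\]
Hence the independent pairs and the terms $X_1$ together contribute $O(\Sigma^2)$.

To sum the terms $X_2$, we may restrict to $b'\le b$. At most one $w$ in \eqref{eq:unfold} has $|w|<\frac12$, so $X_2\ll rP^2/b^2$. Moreover, $X_2\ne0$ requires $|b'\ell(y)-b\ell(y')|<1$ for some $y\in\Delta_P$ and $y'\in\Delta_{P'}$. This forces $P'\asymp b'P/b$, which leaves $O(1)$ values of $P'$. Finally, $b$ divides $u_1$, and $u'$ is determined by $u$, $b$, $b'$. The total is therefore
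\[
\ll\sum_{P,u}P^2r(P,u)\sum_{b\mid u_1}\frac1b .
\]
We have $\sum_{u_1\le Y}\sum_{b\mid u_1}1/b\le\zeta(2)Y$, and $r(P,u)$ is nonincreasing in $u_1$. Summation by parts shows that the last display is at most $\zeta(2)\Sigma$. This proves \eqref{eq:second}.
\end{proof}

\section{Measure estimates}\label{sec:measure}

We now prove Theorem \ref{th:general}. If $l=1$, then $f$ is a $C^1$ submersion near almost every point, so locally it pulls null sets back to null sets. It is then enough to treat the identity map of $\R^n$, which is $2$-nondegenerate. We may thus assume $l\ge2$. By Lemma \ref{lem:normal}, it suffices to show that for almost every $(x,z)\in B$ the inequality
\begin{equation}\label{eq:local}
\|qx+u\cdot g(x,z)+\theta\|<\Psi(q,u)
\end{equation}
has infinitely many solutions $(q,u)\in\N\times\N^k$. With $\delta$ as in Proposition \ref{prop:equi}, set
\[
\kappa=\frac{\delta}{24n},\qquad\tau=\frac{\delta}{8d}.
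\]

For $Q$ a power of $2$ and $u\in\N^k$, define
\[
\mu(Q,u)=\begin{cases}\min\{1,Q\Psi(Q,u)\},&|u|\le(2Q)^\kappa\text{ and }Q\Psi(Q,u)\ge Q^{-n\kappa},\\0,&\text{otherwise.}\end{cases}
\]
This is nonincreasing in $u_1$. By \eqref{eq:cusp} and monotonicity in $q$, the sum of $Q\Psi(Q,u)$ over all $Q$ and $|u|\le(2Q)^\kappa$ diverges. The terms smaller than $Q^{-n\kappa}$ have a finite sum, because $k<n$. Truncating the others at $1$ does not affect divergence. Hence
\begin{equation}\label{eq:mudiv}
\sum_{Q,u}\mu(Q,u)=\infty .
\end{equation}

Let $C$ and $R$ be as in Section \ref{sec:fourier}. Let $\mathcal Q(C)$ be the set of powers of $2$ in $[8R,RC^\tau]$, and put
\[
W(C)=\sum_{Q\in\mathcal Q(C)}\sum_u\mu(Q,u).
\]
Every $Q\in\mathcal Q(C)$ is at most $C^3$. So whenever $Q\in\mathcal Q(C)$ and $\mu(Q,u)>0$, we have
\begin{equation}\label{eq:sizes}
|u|\le2C^{\delta/8},\qquad\mu(Q,u)\ge C^{-\delta/8}.
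\end{equation}
Let $\mathcal E(C)$ be the set of $(x,z)\in B$ such that
\[
\|qx+u\cdot g(x,z)+\theta\|<\frac{\mu(Q,u)}{2Q}
\]
for some $Q\in\mathcal Q(C)$, some $u\in\N^k$, and some integer $q$ with $R/4\le q\le Q$.

\begin{lemma}\label{lem:local}
For all large $C$ and every cube $B_0\subset B$ of side at least $C^{-\tau}$,
\[
\leb(\mathcal E(C)\cap B_0)\gg\min\{1,W(C)\}\leb(B_0).
\]
\end{lemma}

\begin{proof}
We may assume $W(C)>0$, and then $W(C)\ge C^{-\delta/8}$. Write $B_0=I_0\times Z'$ and let $I'$ be the left half of $I_0$. Then $I_M\subset I_0$ for all $M\in\mathcal F$. Define the model \eqref{eq:E} by
\[
r(P,u)=\frac{\mu(4RP,u)}{128P^2}\quad\text{if }4RP\in\mathcal Q(C),
\]
and $r(P,u)=0$ otherwise. Thus $\Sigma=W(C)/128$. Put $\eta=C^{-\delta/2}$.

Fix $z\in Z'$ and one of the products $M\gamma$, which we now denote by $\left(\begin{smallmatrix}a&a'\\c&c'\end{smallmatrix}\right)$. Recall that $R/4<c,c'\le R$. Write $A$ and $\xi$ for its data \eqref{eq:Axi}, and parametrize $I_{M\gamma}$ by
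\[
x_s=\frac{(1-s)a+sa'}{c_s},\qquad c_s=(1-s)c+sc',\qquad0\le s\le1 .
\]
Note that $dx_s/ds=c_s^{-2}\ge R^{-2}$. We claim that
\begin{equation}\label{eq:claim}
\dist\bigl((A_*,\xi_*),(A,\xi)\bigr)\le\eta\ \text{ and }\ s\in E(A_*,\xi_*)\quad\Longrightarrow\quad(x_s,z)\in\mathcal E(C),
\end{equation}
the distance being taken on the torus.

Let $(P,u,y_*)$ be a triple whose interval contains $s$, and let $Q=4RP$. For $q,p\in\Z$, consider $F(x)=qx+p+u\cdot g(x,z)+\theta$ and the vector
\[
y=\bigl(cF(x_0),\ c'F(x_1)\bigr)=(q,p)M\gamma+uA+\xi .
\]
Since $M\gamma$ is unimodular, we can choose $q$ and $p$ so that $y=y_*+O(|u|\eta)$. By \eqref{eq:sizes} and the bound $P\le C^{\delta/8}$,
\begin{equation}\label{eq:small}
P|u|\eta\ll C^{-\delta/8}\mu(Q,u).
\end{equation}

We first locate $q$. As $x_1-x_0=1/(cc')$, we have
\[
cy_2-c'y_1=\frac{F(x_1)-F(x_0)}{x_1-x_0}=q+O(|u|).
\]
The same expression formed with $y_*$ lies between $RP/4$ and $2RP$. The two expressions differ by $O(R|u|\eta)$. Hence $R/4\le q\le Q$ for large $C$.

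Next, $x_s$ is the convex combination of $x_0$ and $x_1$ with weights $(1-s)c/c_s$ and $sc'/c_s$. Since $F''\ll|u|$ and $x_1-x_0\ll R^{-2}$, linear interpolation gives
\[
c_sF(x_s)=(1-s)y_1+sy_2+O(|u|R^{-3}).
\]
Replacing $y$ by $y_*$ and using \eqref{eq:affine} and \eqref{eq:small}, we find that for large $C$
\[
|F(x_s)|\le\frac4R\bigl(2Pr(P,u)+O(|u|\eta)\bigr)=\frac{\mu(Q,u)}{4Q}\bigl(1+O(C^{-\delta/8})\bigr)<\frac{\mu(Q,u)}{2Q}.
\]
This proves \eqref{eq:claim}.

Now define a function on $\T^{k\times2}\times\T^2$ by
\[
\Phi(A,\xi)=\sup_{A_*,\xi_*}\Bigl(\leb E(A_*,\xi_*)-\eta^{-1}\dist\bigl((A_*,\xi_*),(A,\xi)\bigr)\Bigr).
\]
It is $\eta^{-1}$-regular and satisfies $\Phi\ge\leb E$. By Proposition \ref{prop:model}, $\Phi_0\gg\min\{1,W(C)\}$ everywhere. Points at distance greater than $\eta$ give negative values in the supremum and can be ignored. Therefore \eqref{eq:claim} shows that
\[
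\leb\{x\in I_{M\gamma}\colon(x,z)\in\mathcal E(C)\}\ge R^{-2}\Phi\bigl(A(M\gamma,z),\xi(M\gamma)\bigr).
\]

Sum this over the intervals $I_{M\gamma}$, whose interiors are disjoint, and integrate over $z$. By Proposition \ref{prop:equi}, \eqref{eq:count}, and $\#\mathcal G\gg D^2$, there is a constant $c_0>0$ such that
\[
\leb(\mathcal E(C)\cap B_0)\ge c_0\min\{1,W(C)\}\leb(B_0)-O(C^{-\delta/2}).
\]
The first term is at least $c_0C^{-\delta/4}$, so it dominates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Let $\mathcal E'(C)$ be the union of the dyadic subcubes of $B$ of side $C^{-10}$ that meet $\mathcal E(C)$. Across such a cube, each of the relevant functions $qx+u\cdot g+\theta$ varies by $O(C^{-7})$. For large $C$ this is less than $\mu(Q,u)/(2Q)$, by \eqref{eq:sizes}. Since
\[
\mu(Q,u)/Q\le\Psi(Q,u)\le\Psi(q,u),
\]
every point of $\mathcal E'(C)$ admits a solution of \eqref{eq:local} with $q\ge R/4$.

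Let $C_j=2^{\lfloor(1+\tau/4)^j\rfloor}$, and let $R_j$ be the corresponding value of $R$. Then
\[
R_{j+1}/R_j\ll(C_{j+1}/C_j)^2\ll C_j^{\tau/2}.
\]
So the sets $\mathcal Q(C_j)$ cover all large powers of $2$, and \eqref{eq:mudiv} gives $\sum_j\min\{1,W(C_j)\}=\infty$. This series still diverges over some residue class of $j$ to any fixed modulus. Choosing the modulus large and relabeling, we obtain a sequence with
\[
C_{j+1}^{\tau}\ge C_j^{10},\qquad\sum_j\min\{1,W(C_j)\}=\infty .
\]

Fix a large $j_0$. Up to a null set, the complement in $B$ of $\mathcal E'(C_{j_0})\cup\dots\cup\mathcal E'(C_j)$ is a union of dyadic cubes of side $C_j^{-10}\ge C_{j+1}^{-\tau}$. By Lemma \ref{lem:local}, the set $\mathcal E'(C_{j+1})$ covers a proportion at least $c_1\min\{1,W(C_{j+1})\}$ of each of these cubes, where $c_1\in(0,1)$ is a constant. Hence
\[
\leb\Bigl(B\setminus\bigcup_{j\ge j_0}\mathcal E'(C_j)\Bigr)\le\prod_{j>j_0}\bigl(1-c_1\min\{1,W(C_j)\}\bigr)=0 .
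\]
Almost every point of $B$ therefore lies in infinitely many of the sets $\mathcal E'(C_j)$, and has solutions of \eqref{eq:local} with $q$ arbitrarily large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{cor:poly}]
Take $\Psi(\bm q)=\psi(q_1\cdots q_n)$. We check \eqref{eq:cusp} for every $\kappa\in(0,1]$. Let $H$ be a large power of $2$, and let $u\in\N^k$ satisfy $|u|\le H^{\kappa/(4k)}$. There are $\gg H/(u_1\cdots u_k)$ integers $q$ with $H/2<qu_1\cdots u_k\le H$. Each of them is at least $H^{1/2}$, so that $|u|\le q^\kappa$. Summing over $u$, we see that these vectors contribute $\gg_\kappa H(\log H)^{n-1}\psi(H)$ to \eqref{eq:cusp}. The sum over $H$ diverges by \eqref{eq:div} and the monotonicity of $\psi$.

Up to a null set, $U$ is the union over $l$ of the open sets on which $f$ is $l$-nondegenerate. Applying Theorem \ref{th:general} on each of them proves Theorem \ref{th:main}.

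The first inequality of Corollary \ref{cor:poly} is the case $f(t)=(t,\dots,t^n)$ and $\theta=0$. For the second, apply Theorem \ref{th:general} to $f(t)=(t,\dots,t^{n+1})$, with $\Psi(\bm q)=\psi(q_1\cdots q_n)$ if $q_{n+1}=1$ and $\Psi(\bm q)=0$ otherwise. The computation above again verifies \eqref{eq:cusp}.
\end{proof}

\end{document}
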